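\documentclass[a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}\newcommand{\1}{\mathbf 1}\newcommand{\nn}{\mathfrak n}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Subdiffusivity of a random walk in a dynamic random environment\\ with slow polynomial mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a uniformly elliptic random walk on $\ZZ$ in a stationary dynamic environment that is independent from site to site and has time correlations of order $t^{-\alpha}$. At weak coupling, we find a transition at $\alpha=1/2$. For $\alpha\geqslant1/2$, the walk satisfies an invariance principle. For $\alpha$ slightly below $1/2$, it is polynomially subdiffusive: its variance grows with exponent $1-(2(1-\log2)+o(1))(1/2-\alpha)^2$. The proof is a multi-scale renormalization in which the effective disorder settles near a nonzero fixed point.
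\end{abstract}

\section{Introduction}

A static random environment can change the scaling of a random walk on $\ZZ$ completely. The walk can be transient with zero speed (\cite{Sol}), and in the recurrent case it moves by only $\log^2t$ in time $t$ (\cite{Sin}). Traps are responsible for both effects. When the environment evolves, traps have a finite lifetime, and a basic question is how slowly they must disappear in order to affect the scaling.

Most results concern environments that mix fast enough for the walk to behave classically. Limit theorems hold under uniform mixing conditions (\cite{AHR}, \cite{BV}). Without uniformity, a law of large numbers was proved on $\ZZ$ under a polynomial decoupling inequality, in \cite{BHT} for nearest-neighbor jumps and in \cite{All} for finite-range jumps. Central limit theorems for some polynomially mixing environments, among them independent renewal chains, were obtained in \cite{ABBT}.

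Much less is known about slow mixing. The simulations of \cite{AT} suggest anomalous fluctuations. For the walk on the exclusion process, they have been ruled out away from the critical density (\cite{HKT}, \cite{CKR}), and at that density the scaling is the subject of conjectures (\cite{AT}, \cite{Huv}). For symmetric walks in positively associated environments, lower bounds on the fluctuations are given in \cite{BHKT}. Anomalous scaling has been established in models with an explicit invariant measure, such as divergence-free drifts (\cite{FW}) and static gradient drifts (\cite{ABK}).

In this paper, every site carries an independent long-memory Gaussian process with covariance $(1+|t|)^{-\alpha}$, and the local drift is a bounded odd function of it. We determine the threshold for diffusive behavior at weak coupling, and we compute the anomalous exponent to leading order beyond it. We know of no earlier proof of polynomial subdiffusivity for a uniformly elliptic walk in a stationary environment with power-law time correlations.

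Here is why the threshold is $1/2$. Suppose that at time $t$ the walk has diffusivity $D$ and mobility $\mu$, meaning that raising the environment by a small constant creates $\mu$ times as much drift. The walk explores $r=\sqrt{Dt}$ sites, on which the space-time average of the environment has size $t^{-\alpha/2}r^{-1/2}$. The resulting displacement, divided by $r$, is $\eps=\mu D^{-3/4}t^{1/4-\alpha/2}$. For constant $\mu$ and $D$, this grows exactly when $\alpha<1/2$. We prove a discrete version of the equations
\begin{equation}\label{e:heur}
\frac{d\log\mu}{d\log t}\approx-\frac{\eps^2}{4\sqrt\pi},\qquad \frac{d\log D}{d\log t}\approx-\frac{1-\log2}{2\pi}\,\eps^4 .
\end{equation}
The first one stops the growth at $\eps^2\approx2\sqrt\pi(1/2-\alpha)$. The second one then makes $D$ decay like a power of $t$.

\paragraph{Outline of the paper.}
Section \ref{s:frame} presents the model, the main results (Theorems \ref{t:sub} and \ref{t:diff}) and the tools. In Section \ref{s:run}, we show that the transition kernel stays close to a heat kernel as long as $\eps$ is small. In Section \ref{s:flow}, we prove \eqref{e:heur}. The theorems are deduced from these two facts in Section \ref{ss:final}.

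\paragraph{Conventions.}
We write $\nabla f(x)=\frac12(f(x+1)-f(x-1))$ and $\nabla^+f(x)=f(x+1)-f(x)$, and $\Delta$ is the discrete Laplacian. When an operator is applied to $x$ or $x^2$, these denote functions on $\ZZ$. The $L^q(\PP)$ norm is $\|\cdot\|_q$. An exponent written $C$ is an absolute constant that may change from line to line. The notations $\lesssim$ and $O(\cdot)$ hide constants that may depend on $q$, on the function $\varphi$ below and on the parameters $a,p,\kappa$ of Section \ref{sss:road}. They never depend on $\beta$ or on the scale, and they are uniform in $\alpha\in[0.49,1/2]$.

\section{Framework}\label{s:frame}

\subsection{Setup of the problem and main results}

Let $\alpha>0$. Let $(\xi_t(x))_{t\in\RR}$, $x\in\ZZ$, be independent centered stationary Gaussian processes with
\[\EE[\xi_s(x)\xi_t(x)]=(1+|t-s|)^{-\alpha}.\]
We call $\xi(x)$ the column at $x$. Fix an odd measurable function $\varphi:\RR\to[-1,1]$ such that $\varphi_1:=\EE[\xi_0(0)\varphi(\xi_0(0))]>0$, for instance the sign function. The environment is $\omega_t(x)=\varphi(\xi_t(x))$. Its time covariance is asymptotic to $\varphi_1^2t^{-\alpha}$.

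\begin{definition}
Let $\beta\in(0,1/2]$. Each site has an independent Poisson clock of rate $2$, whose rings carry independent uniform marks $U\in[0,1]$. When the clock of $x$ rings at time $t$, a walker at $x$ jumps to $x+1$ if $U\leqslant(1+\beta\omega_t(x))/2$, and to $x-1$ otherwise. We denote by $\Phi_{s,t}(x)$ the position at time $t$ of the walker started from $x$ at time $s$, and we set $X_t=\Phi_{0,t}(0)$.
\end{definition}

We write $\PP$ for the annealed law and $\PP^\omega$ for the law given $\xi$. Each map $\Phi_{s,t}$ is nondecreasing. The model is invariant under translations and under the symmetry $(x,\xi)\mapsto(-x,-\xi)$, so $\EE X_t=0$.

\begin{theorem}[subdiffusive regime]\label{t:sub}
For every $\eta>0$ there exist $a_0,\beta_0>0$ such that, for $\alpha\in(1/2-a_0,1/2)$, $\beta\in(0,\beta_0)$ and all large $t$,
\[\left|\frac{\log\EE[X_t^2]}{\log t}-\Big(1-2(1-\log2)\big(\tfrac12-\alpha\big)^2\Big)\right|\leqslant\eta\,\big(\tfrac12-\alpha\big)^2.\]
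Moreover, almost surely, $|X_t|\leqslant t^{1/2-(1-\log2-\eta)(1/2-\alpha)^2}$ for all large $t$.
\end{theorem}

\begin{theorem}[diffusive regime]\label{t:diff}
For every $\alpha\geqslant1/2$ there exists $\beta_0>0$ such that, for $\beta\in(0,\beta_0)$, the law of $(X_{ts}/\sqrt t)_{s\geqslant0}$ under $\PP^\omega$ converges in probability, as $t\to\infty$, to that of a Brownian motion with a deterministic positive variance.
\end{theorem}

In both theorems, $\beta$ is fixed and $t\to\infty$. The exponent does not depend on $\beta$ or $\varphi$ at the order at which we compute it. We do not treat large $\beta$ or $\alpha\leqslant1/2-a_0$, and we do not construct a scaling limit for $\alpha<1/2$.

\subsection{Comparison with earlier work}

In \cite{BHT} and \cite{All}, boxes at vertical distance $H$ must decouple at rate $H^{-\alpha}$, with $\alpha>8$ and $\alpha>11$ respectively, and the conclusion concerns the speed. Those works allow general spatial dependence and need no small parameter. Here the speed vanishes by symmetry, we study fluctuations, and we go down to correlations that are not integrable in time. From \cite{BHT} we keep the monotone coupling of walkers.

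Renormalizing the quenched transition kernel is the idea of Bricmont and Kupiainen \cite{BK}. Measuring it in a norm of H\"older type is due to Sznitman and Zeitouni \cite{SZ}. In those works the disorder vanishes at large scales. Expansions around a critical dimension, with an anomalous exponent appearing at second order, go back to the physics papers \cite{Luc} and \cite{Fis} on static environments. The recent work \cite{ABK} controls a disorder of constant strength at all scales in a static reversible model. Our model has no explicit invariant measure. Instead, we use the $2$-variation norm, in which every monotone kernel is a contraction, however atypical the environment.

\subsection{Tools of the proof}

\subsubsection{Mixing property}

Let $\cF_t=\sigma(\xi_s,\,s\leqslant t)$. For a function $F$ of $\xi$ on a bounded time interval, let $\partial_yF$ be the derivative at $0$ of $\EE F$ with respect to a constant added to the column at $y$. Let $\partial F=\sum_y\partial_yF$.

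We use the following form of Nelson's theorem (\cite[Chapters 4 and 5]{Jan}). Suppose that the orthogonal projection from one Gaussian space to another has norm at most $\varrho$. Then conditional expectation maps the $k$-th chaos to the $k$-th chaos with norm at most $\varrho^k$, and it is a contraction from $L^{1+\varrho}$ to $L^{1+1/\varrho}$. Also, $\|\cdot\|_q\leqslant(q-1)^{k/2}\|\cdot\|_2$ on the $k$-th chaos, for $q\geqslant2$.

\begin{lemma}\label{l:mix}
Let $T\geqslant1$, $q\geqslant2$, and let $F\in L^q$ be a centered function of $\xi$ on $\ZZ\times[0,T]$.
\begin{enumerate}
\item[(a)] $\sum_y(\partial_yF)^2\lesssim T^\alpha\|F\|_2^2$.
\item[(b)] For $n\geqslant0$, we have $\|\EE[F|\cF_{-nT}]\|_q\lesssim(1+n)^{-\alpha/2}\|F\|_q$. If $\alpha\leqslant1$, we also have
\[\|\EE[F|\cF_{-nT}]\|_q\lesssim((1+n)T)^{-\alpha/2}\Big(\sum_y(\partial_yF)^2\Big)^{1/2}+(1+n)^{-\alpha}\|F\|_q.\]
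\item[(c)] There is a constant $n_0$ such that $\PP(A\cap B)\leqslant(\PP(A)\PP(B))^{9/10}$ whenever $A\in\cF_{-n_0T}$ and $B$ depends on $\xi$ on $\ZZ\times[0,T]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $(1+|t|)^{-\alpha}=\int_0^\infty e^{-\gamma|t|}\nu(d\gamma)$, where $\nu(d\gamma)=\Gamma(\alpha)^{-1}\gamma^{\alpha-1}e^{-\gamma}d\gamma$. Let $Y=\int\xi_t(0)\,m(dt)$ for a finite signed measure $m$ on $[0,T]$. Then $\|Y\|_2^2=\int\|m\|_\gamma^2\,\nu(d\gamma)$, where $\|m\|_\gamma$ is the standard deviation of the same integral for a stationary Ornstein--Uhlenbeck process of rate $\gamma$. For that process, the squared Cameron--Martin norm of $f$ is $f(0)^2+\frac1{2\gamma}\int_0^T(f'+\gamma f)^2$. Since $\nu([\frac1{2T},\frac1T])\gtrsim T^{-\alpha}$, we get
\begin{equation}\label{e:CM}
\Big|\int f\,dm\Big|\lesssim T^{\alpha/2}\big(\|f\|_\infty+T\|f'\|_\infty\big)\|Y\|_2 .
\end{equation}
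Taking $f=1$ shows that $\partial_yF=\EE[FW_y]$, where $W_y$ is linear in the column at $y$ and $\|W_y\|_2^2\lesssim T^\alpha$. This gives (a).

If $Y'=\int\xi_t(0)\,m'(dt)$ with $m'$ on $(-\infty,-u]$, then
\[\EE[YY']=\int e^{-\gamma u}\Big(\int e^{-\gamma t}m(dt)\Big)\Big(\int e^{\gamma(t+u)}m'(dt)\Big)\nu(d\gamma).\]
The last bracket is at most $\|m'\|_\gamma$ in absolute value. The Cauchy--Schwarz inequality and \eqref{e:CM} with $f=e^{-\gamma t}-1$ give
\[\|\EE[Y|\cF_{-u}]\|_2\lesssim u^{-\alpha/2}|\partial Y|+(T/u)^{1+\alpha/2}\|Y\|_2 .\]
The columns are independent, so for $u=nT$ Nelson's theorem applies with $\varrho\lesssim n^{-\alpha/2}$. This gives (c). For large $n$, we get (b) by applying the last display to the first chaos and summing over the higher ones. For bounded $n$, (b) is trivial.
\end{proof}

\subsubsection{Monotone kernels and $2$-variation}

Let $K_{s,t}f(x)=\EE^\omega f(\Phi_{s,t}(x))$. Given $D>0$, let $G_u=e^{uD\Delta}$, with kernel $h_u$. It also comes from a monotone flow. For an interval $I\subseteq\ZZ$, set
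\[[f]_I=\sup_{x_0<\dots<x_n\in I}\Big(\sum_j|f(x_{j+1})-f(x_j)|^2\Big)^{1/2},\qquad\|f\|_{V(I)}=\sup_I|f|+[f]_I .\]
For an operator $Q$, set $|Q|_I=\sup\{\|Qf\|_{V(I)}:\|f\|_V\leqslant1\}$. We omit $I$ when $I=\ZZ$. The norm $\|\cdot\|_V$ is submultiplicative, and composition with a nondecreasing map does not increase it. Hence
\begin{equation}\label{e:contr}
|K_{s,t}|\leqslant1,\qquad|G_u|\leqslant1,
\end{equation}
and a convolution has norm at most the $\ell^1$ norm of its kernel. In particular, changing $D$ by a relative amount $\delta\leqslant1/2$ changes $G_u$ by $O(\delta)$ in norm.

\begin{fact}\label{f:var}
For every partition of $\ZZ$ into intervals, $\|f\|_V^2\lesssim\sum_I\|f\|_{V(I)}^2$. If $Du\gtrsim1$, then
\[\|G_uf\|_V\lesssim(Du)^{-1/4}\|f\|_{\ell^2},\qquad\|\nabla^+G_uf\|_{\ell^2}\lesssim(Du)^{-1/4}[f].\]
\end{fact}

\begin{proof}
In a sum defining $[f]$, each interval contains an endpoint of at most two increments that leave it. This gives the first bound. For the second, take intervals of length $\lceil\sqrt{Du}\rceil$ and use $\|f\|_{V(I)}\lesssim|I|^{-1/2}\|f\|_{\ell^2(I)}+|I|^{1/2}\|\nabla^+f\|_{\ell^2(I)}$. For the third, use $\sum_y\nabla^+h_u(y)=0$ and $\|f(\cdot+y)-f\|_{\ell^2}^2\leqslant|y|\,[f]^2$.
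\end{proof}

\subsubsection{Road map and choice of the constants}\label{sss:road}

At each step of the renormalization we have a small number $\eps$. We set $\lambda=\eps^{-\kappa}$, and we compose at most $2\eps^{-a}$ time blocks. We first keep the kernel within $\eps^{1-a}$ of a heat kernel. We then approximate it, up to $o(\eps^4)$, by an explicit expansion of order four, on which \eqref{e:heur} can be computed.

The constants are chosen in the following order. First, $a\in(0,1/100)$ is so small that all exponents of the form $Ca$ below are less than $1/10$. We set $i=\lceil100/a\rceil$ and $p=40i$. Then $\kappa$ is small compared with $a/i$. Finally we choose, each small in terms of the previous ones, an upper bound $\bar\eps$ for $\eps$, then $a_0$, then $\beta_0$. We always assume $\alpha\geqslant1/2-a_0$, and we put $\bar\alpha=\min(\alpha,3/4)$. When $\alpha>1/2$, we set $\vartheta=(\bar\alpha-1/2)/4$ and also take $\kappa$ small compared with $a\vartheta$.

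A quantity is \emph{negligible} if its $L^q$ norm is $O(\eps^n)$ for all $q$ and $n$. We write $\nn$ for such quantities.

\subsubsection{Localization in boxes}\label{sss:loc}

Fix $T\geqslant1$ and $D$, with $r=\sqrt{DT}\geqslant1/4$, and assume that
\begin{equation}\label{e:weak}
\PP\big(\sup\nolimits_{s\leqslant T}|X_s|\geqslant20r\big)\leqslant1/4 .
\end{equation}
If the walker started at time $0$ from the middle of an interval stays in its interior until time $T$, then no walker crosses that interval during $[0,T]$. These events are independent for disjoint intervals. Therefore \eqref{e:weak} implies, for some $c>0$,
\begin{equation}\label{e:tail}
\PP\big(\sup\nolimits_{s\leqslant T}|X_s|\geqslant Mr\big)\lesssim e^{-cM}\qquad\text{for all }M\geqslant1 .
\end{equation}
We partition $\ZZ$ into intervals of length $\lceil r\rceil$, called \emph{cells}, and write $I^M$ for the $Mr$-neighborhood of a cell $I$. For a random operator that is covariant under translations, we set $\|Q\|_q=\|\,|Q|_I\|_q$.

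\begin{definition}
A random operator $Q$ is \emph{local at scale $T$} if the following holds.
\begin{itemize}
\item It is a function of $\xi$ on $\ZZ\times[0,T]$, covariant under translations and under the symmetry of the model. It satisfies $Q1=0$, and $\|Q\|_q\lesssim\eps^{-C}$ for every $q$.
\item For each cell $I$ and $M\geqslant\lambda$, there is an operator $Q^M$ whose rows are indexed by $I$, have sum zero, are supported in $I^M$ and depend only on the columns in $I^M$, such that $\|\,|Q-Q^M|_I\|_q\lesssim\eps^{-C}e^{-cM}$ for every $q$. Here $c>0$ may depend on $q$.
\end{itemize}
We write $Q^\circ$ for the operator equal to $Q^\lambda$ on each cell.
\end{definition}

On a cell, $Q=Q^\circ+\sum_M(Q^{2M}-Q^M)$ with $M=\lambda,2\lambda,\dots$. This allows us to apply $Q$ to polynomials and to define
\[b_1(Q)=\frac{\partial[Qx](0)}{r^{3/2}T^{\alpha/2}},\qquad b_2(Q)=\frac{\EE[Qx^2](0)}{r^2},\qquad b(Q)=|b_1(Q)|+|b_2(Q)|.\]
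By symmetry $\EE[Qx]=0$, so the point $0$ may be replaced by any other. By Lemma \ref{l:mix}(a),
\begin{equation}\label{e:b}
b(Q)\lesssim\lambda^C\|Q\|_2+\nn .
\end{equation}
If $\Lambda$ is a finite union of cells and $y=\max_{I\subseteq\Lambda}|Q^\circ|_I$, then
\[\sum_{I\subseteq\Lambda}\|Q^\circ f\|_{V(I)}^2\lesssim y^2\sum_I[f]_{I^\lambda}^2\lesssim y^2\min\big(\lambda[f]^2,\ \lambda^2r\|\nabla^+f\|_{\ell^2}^2\big).\]
With Fact \ref{f:var}, this gives, for $n\geqslant1$,
\begin{equation}\label{e:smooth}
|\1_\Lambda Q^\circ|\lesssim\lambda y,\qquad|\1_\Lambda Q^\circ G_{nT}|+|G_{nT}\1_\Lambda Q^\circ|\lesssim\lambda y\,n^{-1/4}.
\end{equation}

We need two families of local operators. The first is $K_{0,T}-G_T$. To define its approximations, kill both walks when they leave $I^M$, and apply the result to $f-f(\min I)$. The starting points that survive form an interval. So the error is at most a constant times the sum of the two conditional exit probabilities for the flow started from $I$, and \eqref{e:tail} applies.

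For the second family, let $\alpha<1$ and fix $T_0\geqslant1$ with $DT_0\gtrsim1$. Let $\bar\xi_s(x)$ be the average of $\xi(x)$ over the interval of the grid $T_0\ZZ$ containing $s$. Let $u_s=G_{T_0/2}\bar\xi_s$ and $A_sf=u_s\nabla f$. For $k\leqslant4$ and $T$ a multiple of $T_0$, set
\begin{equation}\label{e:U}
U_k(T)=\int_{0<s_1<\dots<s_k<T}G_{s_1}A_{s_1}G_{s_2-s_1}\cdots A_{s_k}G_{T-s_k}\,ds,\qquad w_T=r^{3/2}T^{\alpha/2-1}.
\end{equation}
For $v\leqslant T$, the kernels $h_v$ and $\nabla h_v$ have $\ell^1$ norms $O(1)$ and $O((Dv)^{-1/2})$, even with the weight $e^{|x|/r}$. On a cell at scale $T_0$, the $V$-norm of $u_s$ is $O(T_0^{-\alpha/2}(DT_0)^{-1/4})$ in every $L^q$. Truncating the kernels therefore shows that $w_T^kU_k(T)$ is local at scale $T$ when $T\leqslant\eps^{-C}T_0$, and that
\begin{equation}\label{e:Ubase}
\|w_{T_0}^kU_k(T_0)\|_q\lesssim\lambda^C .
\end{equation}
Note that $b_1(w_TU_1(T))=1$ and $\EE U_1(T)=0$.

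Now let $2\leqslant N\leqslant2\eps^{-a}$ and cut $[0,NT]$ into $N$ blocks. We write $K_j=K_{(j-1)T,jT}$, $G=G_T$, and $Q_j$ for the copy of $Q$ in block $j$. A \emph{word} is a chronological product of kernels $K_j$ and $G$, possibly empty.

\begin{lemma}\label{l:prod}
Let $P=W_0Q^{(1)}_{j_1}W_1\cdots Q^{(k)}_{j_k}W_k$ be a chronological product over $[0,NT]$ of words and of $k\leqslant5$ local operators. If $1/q=\sum_l1/q_l\leqslant1/2$, then at scale $NT$,
\[\|P\|_q+b(P)\lesssim\eps^{-Ca}\prod_l\|Q^{(l)}\|_{q_l}+\nn .\]
Let $I'$ be a cell at scale $NT$, and let $\Lambda$ be the union of the cells at scale $T$ within distance $20N\lambda r$ of $I'$. Replacing each $Q^{(l)}$ by $\1_\Lambda(Q^{(l)})^\circ$ changes $P$ by a negligible amount in $|\cdot|_{I'}$.
\end{lemma}

\begin{proof}
For a word $W$ with flow $\Phi$ and any operator $Q'$, we have
\begin{equation}\label{e:hull}
|WQ'|_I\lesssim\sum_{\text{cells }I''}\PP^\omega(\text{the interval spanned by }\Phi(I)\text{ meets }I'')\,|Q'|_{I''}.
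\end{equation}
Similarly, $|Q^MQ'|_I\lesssim|Q^M|_I\sum_{I''\cap I^M\neq\emptyset}|Q'|_{I''}$. By \eqref{e:tail} and a union bound, the flow of a word leaves $I^{2NM}$ with probability $O(N^2Me^{-cM})$. Kill each word at that distance and replace each $Q^{(l)}$ by its $M$-th approximation. By H\"older's inequality, the resulting operator approximates $P$ on $I'$ up to $O(\eps^{-C}e^{-c'M})$ in every $L^q$, and it involves $O(NM)$ cells. The same estimates justify the insertion of $\1_\Lambda$. The bound on $\|P\|_q$ now follows from \eqref{e:contr} and H\"older's inequality, after summing over the cells of $\Lambda$. The bound on $b(P)$ follows as in \eqref{e:b}.
\end{proof}

\section{Running parameters}\label{s:run}

\subsection{Definitions and main results}

From now on, the scales $t$, $T$ and the ratios $N$ are powers of $2$, unless stated otherwise. We define
\[D_t=\frac{\EE[X_t^2]}{2t},\qquad r_t=\sqrt{D_tt},\qquad\mu_t=\frac{\partial[K_{0,t}x](0)}t,\qquad\eps_t=\begin{cases}\mu_tD_t^{-3/4}t^{1/4-\alpha/2}&\text{if }\alpha\leqslant1/2,\\ \beta t^{-\vartheta}&\text{if }\alpha>1/2.\end{cases}\]
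Let $\cH(t)$ be the property that $\eps_t>0$, $r_t\geqslant1/2$ and, with $D=D_t$,
\[\PP\big(\sup\nolimits_{s\leqslant t}|X_s|\geqslant10r_t\big)\leqslant1/4,\qquad\|K_{0,t}-G_t\|_p\leqslant\eps_t^{1-a}.\]
We call $t$ \emph{admissible} if $\cH(s)$ holds and $\eps_s\leqslant\bar\eps$ for all scales $s\leqslant t$.

\begin{lemma}\label{l:prop}
The scale $1$ is admissible, and $\eps_1\asymp\beta$. If $t$ is admissible, then $\cH(2t)$ holds, and
\begin{equation}\label{e:slow}
|D_{2t}/D_t-1|\leqslant\eps_t^{3/2},\qquad\text{and, if }\alpha\leqslant1/2,\qquad|\mu_{2t}/\mu_t-1|\leqslant\eps_t^{1/2}.
\end{equation}
\end{lemma}

\begin{lemma}\label{l:flow}
There is an absolute constant $c_1\geqslant1$ such that, if $\alpha\leqslant1/2$, $t$ is admissible and $t\geqslant\eps_t^{-c_1}$, then
\[\log\frac{\mu_{2t}}{\mu_t}=-(1+o(1))\frac{\log2}{4\sqrt\pi}\,\eps_t^2,\qquad\log\frac{D_{2t}}{D_t}=-(1+o(1))\frac{(1-\log2)\log2}{2\pi}\,\eps_t^4.\]
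Here $o(1)$ tends to $0$, uniformly, as $\eps_t\to0$ and $\alpha\to1/2$.
\end{lemma}

These two lemmas are proved in Sections \ref{ss:prop} and \ref{s:flow}. The next one converts closeness of kernels into closeness of paths.

\begin{lemma}\label{l:BM}
Assume \eqref{e:weak} and $\|K_{0,T}-G_T\|_p\leqslant\eps^{1-2a}$, and let $N\in[\eps^{-a},2\eps^{-a})$. As $\eps\to0$, uniformly in all other parameters, the law of $(X_{NTs}/\sqrt{2DNT})_{s\geqslant0}$ under $\PP^\omega$ converges in probability to the Wiener measure.
\end{lemma}

\begin{proof}
Fix a time horizon $s_0$ and let $\delta_j=K_j-G$. Consider the first $\lceil s_0N\rceil$ blocks and the $O(N\lambda)$ cells nearest to the origin. With probability tending to $1$, in all of them, $|\delta_j^\circ|_I\leqslant\eps^{1/2}$ and the conditional probability that the flow from $I$ leaves $I^\lambda$ during the block is at most $\eps$. We work on this event.

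Replace the increment of $X$ over a block by $0$ if such an exit occurs. This changes the path with probability $O(N\eps)$. The modified increments are $O(\lambda r)$. Given the past, they have mean $O(\lambda\eps^{1/2}r)$ and second moment $2r^2(1+O(\lambda^2\eps^{1/2}))$. Since $N\lambda^2\eps^{1/2}\to0$ and $\lambda/\sqrt N\to0$, the martingale invariance principle (\cite[Theorem 7.1.4]{EK}) applies. The oscillations within blocks are $O(\lambda r)=o(r\sqrt N)$.
\end{proof}

\subsection{Proof of Theorems \ref{t:sub} and \ref{t:diff}}\label{ss:final}

If $\alpha>1/2$, every scale is admissible by Lemma \ref{l:prop}, and $D_t$ converges in $(0,\infty)$ by \eqref{e:slow}. Lemma \ref{l:BM}, with $\eps=\eps_t$ and $NT=t$, gives Theorem \ref{t:diff} along powers of $2$. The general case follows because the convergence is functional.

Now let $\alpha\leqslant1/2$. By \eqref{e:slow}, as long as the scales are admissible, $\beta t^{-\iota}\lesssim\eps_t\lesssim\beta t^{\iota}$, where $\iota=O(a_0+\bar\eps^{1/2})$ may be assumed smaller than $1/(4c_1)$. Thus $\eps_t\lesssim\beta^{1/2}$ for $t\leqslant\beta^{-2c_1}$, and $t\geqslant\eps_t^{-c_1}$ for larger $t$. For these larger scales, Lemma \ref{l:flow} gives
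\begin{equation}\label{e:logistic}
\log\frac{\eps_{2t}^2}{\eps_t^2}=\Big(\frac12-\alpha-(1+o(1))\frac{\eps_t^2}{2\sqrt\pi}\Big)\log2 .
\end{equation}
So $\eps_t^2$ can only increase when it is less than $8a_0$, and then by a factor less than $2$. If $a_0$ and $\beta_0$ are small, $\eps_t$ never exceeds $\bar\eps$, and every scale is admissible.

If $\alpha=1/2$, then \eqref{e:logistic} gives $\eps_t^2\asymp1/\log t$ for large $t$. Hence $\sum_t\eps_t^4<\infty$, and $D_t$ converges in $(0,\infty)$ by Lemma \ref{l:flow}. Theorem \ref{t:diff} follows as before.

Let $\alpha<1/2$, and let $\eta'>0$ be small. By our choice of the constants, we may assume that the terms $o(1)$ are less than $\eta'$ in absolute value. Put $g_*=2\sqrt\pi(1/2-\alpha)$. By \eqref{e:logistic}, $\eps_t^2$ increases geometrically while it is below $(1-2\eta')g_*$, and decreases geometrically while it is above $(1+2\eta')g_*$. Near $g_*$, its relative increments are $O(a_0)$. So it eventually stays in $[(1-3\eta')g_*,(1+3\eta')g_*]$. Summing the second formula of Lemma \ref{l:flow}, we get for large $t$
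\[\frac{\log D_t}{\log t}=-(1+O(\eta'))\frac{1-\log2}{2\pi}\,g_*^2=-(1+O(\eta'))\,2(1-\log2)\big(\tfrac12-\alpha\big)^2.\]
For real $s\in[t/2,t]$, we have $\EE[X_s^2]\lesssim r_t^2$ by \eqref{e:tail}, and $\EE[X_s^2]\gtrsim r_t^2$ by Lemma \ref{l:BM}. This proves the first claim of Theorem \ref{t:sub}. The second follows from \eqref{e:tail} with $M=\log^2t$ and the Borel--Cantelli lemma. \qed

\subsection{Propagation: proof of Lemma \ref{l:prop}}\label{ss:prop}

We use the notation of Section \ref{sss:loc}. The linearization of $K_1\cdots K_N$ around $G^N$ is
\[\cL Q=\sum_{j=1}^NG^{j-1}Q_jG^{N-j}.\]
Its effect on the two coefficients is explicit:
\begin{equation}\label{e:bL}
b_1(\cL Q)=N^{1/4-\alpha/2}b_1(Q),\qquad b_2(\cL Q)=b_2(Q).
\end{equation}

\subsubsection{The linear term}

The next lemma says that $\cL$ contracts everything else.

\begin{lemma}\label{l:lin}
Let $Q$ be local at scale $T$, and let $q\geqslant4$. Then
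\[\|\cL Q\|_q\lesssim|b_2(Q)|+\lambda^CN^{1/4-\bar\alpha/2}\|Q\|_q+\nn .\]
If $\alpha\leqslant1/2$, we also have $\|\cL Q\|_q\lesssim\lambda^C\big(b(Q)+N^{-1/8}\|Q\|_q\big)+\nn$.
\end{lemma}

\begin{proof}
Write $\mathfrak q=\|Q\|_q+\nn$.

\paragraph{Step 1: the mean.} The operator $\EE Q$ is a symmetric convolution of mass zero. So $(\EE Q)f=k*\Delta f$, where $k(y)=\EE[Q(x-y)_+](0)$. We have $\sum_yk(y)=r^2b_2(Q)/2$ and, by locality, $\sum_y|y||k(y)|\lesssim\lambda^Cr^3\mathfrak q$. Hence
\[|\cL(\EE Q)|\leqslant N\|k*\Delta h_{(N-1)T}\|_{\ell^1}\lesssim|b_2(Q)|+\lambda^CN^{-1/2}\mathfrak q .\]

\paragraph{Step 2: the fluctuations.} Let $I'$ be a cell at scale $NT$. Let $\chi$ equal $1$ within distance $\lambda r\sqrt N$ of $I'$, vanish beyond twice that distance, and be affine in between. By \eqref{e:hull}, we may replace $Q-\EE Q$ by $\tilde Q=\chi\,(Q^\circ-\EE Q^\circ)$ at a negligible cost. This involves $O(\lambda\sqrt N)$ cells. By \eqref{e:smooth}, the terms $j=1$ and $j=N$ contribute at most $\lambda N^{-1/4}(\lambda\sqrt N)^{1/q}\mathfrak q\leqslant\lambda^2N^{-1/8}\mathfrak q$, up to a constant.

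We group the other $j$ according to the side of $N/2$ on which they lie, and to the dyadic $J$ such that $\min(j-1,N-j)\in[J,2J)$. Within a group, write
\[G^{j-1}\tilde Q_jG^{N-j}=G_uS_jG_{u'},\qquad S_j=G_v\tilde Q_jG_{v'},\]
where $u,u'$ do not depend on $j$, and where $u\asymp v\asymp JT$ and $u'\asymp v'\asymp NT$, or the other way round. Let $F_j(x,z)=(S_j\1_{(z,\infty)})(x)$, so that $S_jf=\sum_zF_j(\cdot,z)\nabla^+f(z)$. Set $\tn F=(\sum_{x,z}\|F(x,z)\|_q^2)^{1/2}$. By Fact \ref{f:var}, the group contributes at most a constant times
\begin{equation}\label{e:HS}
r^{-1}(JN)^{-1/4}\,\tn{\textstyle\sum_jF_j}.
\end{equation}
The variable $F_j(x,z)$ is a sum over cells $I$ of centered variables, which are independent at distance $3\lambda r$. The one indexed by $I$ has $L^q$ norm $\lesssim\mathfrak q\sum_{y\in I}h_v(x-y)\sum_{y'\in I^\lambda}h_{v'}(y'-z)$. Burkholder's inequality gives
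\begin{equation}\label{e:a}
\tn{F_j}^2\lesssim\lambda^C\mathfrak q^2\sqrt N\,r^4\|h_v\|_{\ell^2}^2\|h_{v'}\|_{\ell^2}^2\lesssim\mathfrak a^2,\qquad\text{where }\mathfrak a=\lambda^C\mathfrak q\,rJ^{-1/4}.
\end{equation}
To sum over $j$, we use a dyadic martingale decomposition, in the spirit of \cite{PU}. Let $F_j^n=\EE[F_j|\cF_{(j-n)T}]$, so that $F_j^0=F_j$. For each $n\geqslant1$, the variables $F_j^n-F_j^{2n}$ are martingale differences along each residue class of $j$ modulo $n$. The $F_j^0-F_j^1$ are martingale differences as well. By Burkholder's inequality for these terms, and the triangle inequality for the terms $F_j^{2J}$,
\begin{equation}\label{e:mart}
\tn{\textstyle\sum_jF_j}\lesssim\displaystyle\sqrt J\,\mathfrak a+\sum_{n=1,2,4,\dots,2J}\sqrt{nJ}\,\max_j\tn{F_j^n}.
\end{equation}
By Lemma \ref{l:mix}(b), $\tn{F_j^n}\lesssim n^{-\bar\alpha/2}\mathfrak a$. So \eqref{e:HS} is $O(\lambda^C\mathfrak qJ^{1/2-\bar\alpha/2}N^{-1/4})$. Summing over the groups proves the first claim.

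\paragraph{Step 3: the gain.} Let $\alpha\leqslant1/2$, so that $N^{1/4-\alpha/2}\leqslant\lambda$. We subtract $b_1(Q)w_TU_1(T)$ from $Q$, taking $T_0=T$. By \eqref{e:b}, \eqref{e:Ubase} and the first claim, this reduces the second claim to the case $b_1(Q)=0$.

Let $d(y)=(Q_jx)(y)$ and $\psi_{x,z}(y)=\chi(y)h_v(x-y)h_{v'}(y-z)$. Replacing $G_{v'}\1_{(z,\infty)}$ by its affine approximation at $y$, we get
\[F_j(x,z)=\sum_y\psi_{x,z}(y)d(y)+F_j'(x,z),\qquad\tn{F_j'}\lesssim\mathfrak aJ^{-1/2}.\]
The bound on $F_j'$ is obtained as in \eqref{e:a}, with $\lambda r|\nabla^+h_{v'}|$ in place of $h_{v'}$. Let $k(y)=\partial_0d(y)$. By translation invariance,
\[\partial_w\sum_y\psi_{x,z}(y)d(y)=\sum_y\psi_{x,z}(y)k(y-w).\]
We have $\sum_yk(y)=0$, because $b_1(Q)=0$. By Lemma \ref{l:mix}(a) and locality, $\sum_y|y||k(y)|\lesssim\lambda^C\mathfrak qT^{\alpha/2}r^{5/2}$. Also, $\sum_{x,z}\|\nabla^+\psi_{x,z}\|_{\ell^2}^2\lesssim\lambda r^{-3}J^{-3/2}$. Young's inequality, and Lemma \ref{l:mix}(a) for $F_j'$, give
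\[\sum_{x,z,w}(\partial_wF_j(x,z))^2\lesssim T^\alpha\mathfrak a^2/J .\]
The second bound of Lemma \ref{l:mix}(b) now yields $\tn{F_j^n}\lesssim(n^{-\alpha/2}J^{-1/2}+n^{-\alpha})\mathfrak a$. By \eqref{e:mart}, the quantity \eqref{e:HS} is $O(\lambda^C\mathfrak qJ^{1/2-\alpha}N^{-1/4}\log(2J))$. The sum over the groups is $O(\lambda^C\mathfrak qN^{-1/8})$.
\end{proof}

\subsubsection{The nonlinear term}

Lemma \ref{l:prod} bounds the nonlinear term only at the cost of integrability. To close the induction in $L^p$, we use \eqref{e:contr} and the fact that two distant blocks are rarely both atypical.

\begin{lemma}\label{l:nonlin}
Let $\delta=K_{0,T}-G_T$ and $R=K_1\cdots K_N-G^N-\cL\delta$. If $\|\delta\|_p\leqslant\eps^{1-2a}$ and $N\in[\eps^{-a},2\eps^{-a})$, then $\|R\|_p\lesssim\lambda^CN^{-1/5}\|\delta\|_p+\eps^{1.1}$.
\end{lemma}

\begin{proof}
Take $I'$ and $\Lambda$ as in Lemma \ref{l:prod}. We use that lemma to replace $\delta_j$ by $\1_\Lambda\delta_j^\circ$ in polynomially many products. Let $y_j=\max_{I\subseteq\Lambda}|\delta_j^\circ|_I$, and let $y^*=y_{j^*}$ be the largest of these numbers. Since $R=\sum_{l<j}K_1\cdots K_{l-1}\delta_lG^{j-l-1}\delta_jG^{N-j}$, we have
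\begin{equation}\label{e:R1}
|R|_{I'}\lesssim N^2\lambda^2(y^*)^2+\nn .
\end{equation}
For a second bound, let $\mathcal C$ be the set of blocks within distance $n_0+1$ of $j^*$, and let $y'=\max_{j\notin\mathcal C}y_j$. Replacing $K_j$ by $G$ for all $j\notin\mathcal C$ costs $O(N\lambda y')$. What remains is $G^lWG^m$, where $W$ is the product over $\mathcal C$ and $\max(l,m)\geqslant N/3$. Replace the factors of $W$ by $G$ one at a time, starting on the side of the longer power of $G$. By \eqref{e:contr} and \eqref{e:smooth}, each replacement costs $O(\lambda N^{-1/4}y^*)$. The terms of $\cL\delta$ obey the same bounds. Hence
\begin{equation}\label{e:R2}
|R|_{I'}\lesssim N\lambda y'+\lambda N^{-1/4}y^*+\nn .
\end{equation}
Let $B$ be the event that $y_l,y_j>\eps^{1/4}$ for some $l,j$ with $|l-j|>n_0+1$. Markov's inequality and Lemma \ref{l:mix}(c) give $\PP(B)\lesssim N^C\eps^{1.3p}$. Since $|R|\leqslant2N+2$, the event $B$ contributes $O(\eps^{1.1})$ to $\|R\|_p$.

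Outside $B$, we use \eqref{e:R1} if $y^*\leqslant\eps^{1/8}$. Otherwise $y'\leqslant\eps^{1/4}\leqslant\eps^{1/8}y^*$, and we use \eqref{e:R2}. In both cases $|R|_{I'}\lesssim\lambda N^{-1/4}y^*+\nn$. Finally, $\|y^*\|_p\lesssim(N^2\lambda)^{1/p}\|\delta\|_p+\nn$ and $p\geqslant40$.
\end{proof}

\subsubsection{Conclusion}

\paragraph{Base case.} Up to time $1$, the walk has density $\prod(1\pm\beta\omega)$ with respect to the walk with $\beta=0$, where the product runs over the jumps. This density is $1+O(\beta)$ in every $L^q$, and it involves a number of columns with Poisson tails. Hence $D_1=1+O(\beta)$. Using $\EE X_1=2\beta\int_0^1\EE[\omega_s(X_s)]\,ds$ and Lemma \ref{l:mix}(a), we also get $\mu_1=2\beta(\varphi_1+O(\beta))$. Coupling with the flow at $\beta=0$ gives $|K_{0,1}-G_1|_I\lesssim\beta$ and the bound on the displacement. So the scale $1$ is admissible.

\paragraph{Slow variation.} Let $t$ be admissible. Take $T=t$, $D=D_t$ and two blocks. Then $K_1K_2=G^2+\cL\delta+\delta_1\delta_2$, and $b(\delta_1\delta_2)\lesssim\eps_t^{2-Ca}$ by Lemma \ref{l:prod}. We have $b_2(\delta)=0$ and, for $\alpha\leqslant1/2$, $b_1(\delta)=\eps_t$. So \eqref{e:bL} gives \eqref{e:slow}. In particular $\eps_{2t}>0$ and $r_{2t}\geqslant r_t$.

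\paragraph{Induction step.} Let $\eps=\eps_{2t}$ and $N\in[\eps^{-a},2\eps^{-a})$. First suppose that $T=2t/N\geqslant1$, and take $D=D_T$. By \eqref{e:slow}, $|D_{2t}/D-1|\leqslant\eps$. Moreover $\eps_T\lesssim\eps$ if $\alpha\leqslant1/2$, and $\eps_T=N^\vartheta\eps$ otherwise. Lemma \ref{l:BM} gives the displacement bound in $\cH(2t)$. Lemmas \ref{l:lin} and \ref{l:nonlin} give
\[\|K_{0,2t}-G^N\|_p\lesssim\begin{cases}\lambda^C\big(\eps+N^{-1/8}\eps^{1-a}\big)&\text{if }\alpha\leqslant1/2,\\ \lambda^CN^{-\vartheta}\eps^{1-a}&\text{if }\alpha>1/2.\end{cases}\]
Both bounds are $o(\eps^{1-a})$, and so is the cost of changing $D$ to $D_{2t}$.

If instead $2t<N$, then \eqref{e:slow} gives $\beta\lesssim\eps t^{1/16}\lesssim\eps^{1-a/16}$. The displacement bound follows by coupling with the walk at $\beta=0$. For the kernel, take $T=1$ and $2t$ blocks. Lemmas \ref{l:lin} and \ref{l:prod} give the bound $O(\lambda^C\beta+\eps^{-Ca}\beta^2)=o(\eps^{1-a})$. In both cases $\cH(2t)$ holds if $\bar\eps$ is small. \qed

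\section{Flow of the parameters: proof of Lemma \ref{l:flow}}\label{s:flow}

\subsection{Setup of the proof}

Let $\eps=\eps_t$ and $N\in[\eps^{-a},2\eps^{-a})$. Set $T_s=tN^{s-i}$ for $0\leqslant s\leqslant i$, and $T_{i+1}=2t$. The ratio $\theta=T_0/t$ satisfies $\eps^{102}\lesssim\theta\leqslant\eps^{100}$. By \eqref{e:slow}, $r_t\gtrsim t^{1/4}$. Thus, by taking $c_1$ large, we can make $r_{T_0}$ larger than any prescribed power of $1/\eps$. Also by \eqref{e:slow}, $\eps_{T_s}\lesssim\eps$ and $D_{T_s}/D_t=1+O(\eps^{1.4})$.

Let $(\mu,D)$ be such that $|\mu/\mu_t-1|\leqslant\eps^{1/2}$ and $|D/D_t-1|\leqslant\eps^{1/2}$. With $U_k$ built from $T_0$ as in \eqref{e:U}, we define the effective perturbation
\[\rho_s=\sum_{k=1}^4\mu^kU_k(T_s).\]
Sorting the times in \eqref{e:U} by block, we see that $U_k(T_{s+1})$ is $\cL U_k(T_s)$ plus $O(N^4)$ products. Each product has at least two factors $U_l(T_s)$, whose orders add up to $k$. We start from \eqref{e:Ubase} and $\mu/w_{T_0}\lesssim\eps$. By \eqref{e:b} and Lemma \ref{l:lin}, each of the $i+1$ applications of $\cL$ costs a factor $\lambda^C$. Since $\lambda^i\leqslant\eps^{-a}$, Lemma \ref{l:prod} and an induction on $k$ give, for every $q$,
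\begin{equation}\label{e:Uk}
\|\mu^kU_k(T_s)\|_q\lesssim\eps^{k-Ca}.
\end{equation}
Let $m(T_s)=\partial[(G_{T_s}+\rho_s)x](0)$ and $V(T_s)=\EE[(G_{T_s}+\rho_s)x^2](0)$. By \eqref{e:b} and \eqref{e:Uk},
\[m(t)=\mu t\,(1+O(\eps^{1-Ca})),\qquad V(t)=2Dt\,(1+O(\eps^{2-Ca})).\]
So the continuous map $(\mu,D)\mapsto(\mu\,\mu_tt/m(t),\,2DD_tt/V(t))$ sends our rectangle of parameters into itself. By Brouwer's theorem, we may fix $(\mu,D)$ such that
\begin{equation}\label{e:match}
m(t)=\mu_tt,\qquad V(t)=2D_tt .
\end{equation}
Then $D/D_t=1+O(\eps^{3/2})$. Hence $\delta_s=K_{0,T_s}-G_{T_s}$ satisfies $\|\delta_s\|_p\lesssim\eps^{1-a}$ for $s\leqslant i$. In this section, the index $s$ refers to the scale.

\subsection{Comparison with the effective model}

\begin{lemma}\label{l:comp}
We have $2t\mu_{2t}=m(2t)+O(\eps^{3.9}\mu t)$ and $4tD_{2t}=V(2t)+O(\eps^{4.9}Dt)$.
\end{lemma}

\begin{proof}
Let $Z_s=\delta_s-\rho_s$, $p_s=p/(4s+1)$ and $z_s=\|Z_s\|_{p_s}$. Note that $p_{i+1}\geqslant4$. For a local operator $Q$, let
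\[\mathcal P(Q)=\sum_{k=1}^4\ \sum_{j_1<\dots<j_k}G^{j_1-1}Q_{j_1}G^{j_2-j_1-1}\cdots Q_{j_k}G^{N-j_k},\]
with $N$ replaced by $2$ in the last step. The difference $\delta_{s+1}-\mathcal P(\delta_s)$ is a sum of products containing five copies of $\delta_s$. The difference $\rho_{s+1}-\mathcal P(\rho_s)$ is a sum of products of terms $\mu^lU_l$ with total order at least five. Finally, $\mathcal P(\delta_s)-\mathcal P(\rho_s)-\cL Z_s$ is a sum of products containing one copy of $Z_s$ and between one and three copies of $\delta_s$ or $\rho_s$. By Lemma \ref{l:prod},
\begin{equation}\label{e:Z}
Z_{s+1}=\cL Z_s+E_s,\qquad\|E_s\|_{p_{s+1}}+b(E_s)\lesssim\eps^{0.9}z_s+\eps^{4.9}.
\end{equation}
By \eqref{e:match}, $b(Z_i)=0$. Going backward with \eqref{e:bL}, we get $b(Z_s)\leqslant\sum_{s\leqslant s'<i}b(E_{s'})$. Going forward with Lemma \ref{l:lin}, we get for $s<i$
\[z_{s+1}\lesssim\lambda^C\Big(N^{-1/8}z_s+\eps^{0.9}\sum_{s\leqslant s'<i}z_{s'}+\eps^{4.9}\Big).\]
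Let $M=\max_{s\leqslant i}z_s/(N^{-s/16}+\eps^{4.8})$. The last display shows that $M\leqslant z_0+o(1)(M+1)$, so $M\lesssim1$. Since $N^{-i/16}\leqslant\eps^6$, we obtain $z_i\lesssim\eps^{4.8}$. One more use of \eqref{e:Z} gives $b(Z_{i+1})\lesssim\eps^{4.9}$. This is the claim, because $\mu t\asymp\eps\,r_t^{3/2}t^{\alpha/2}$.
\end{proof}

\subsection{Computation in the effective model}

It remains to compute $m(2t)-2m(t)$ and $V(2t)-2V(t)$. In these expectations, the first and last heat kernels in \eqref{e:U} have no effect, by translation invariance and symmetry. The terms whose times all lie in $[0,t]$, or all lie in $[t,2t]$, cancel. So we only integrate over $s_1<t<s_k$. By parity, only $k=3$ contributes to the first difference, and only $k=2,4$ to the second.

We now measure time in units of $t$ and space in units of $r=\sqrt{Dt}$. We apply the operators to $e^{\mathrm iqx}$ and differentiate at $q=0$. The factors $u$ cut off all momenta beyond $\lambda\theta^{-1/2}$, up to negligible errors. Therefore, replacing the lattice symbols of $\nabla$ and $D\Delta$ by $\mathrm ik$ and $-k^2$ costs $O(\eps^{-C}r^{-2})$, which is $O(\eps^5)$ if $c_1$ is large.

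After this replacement, the drift $\mu u$ has spatial spectrum $g\,\hat C(s,s')e^{-\theta k^2}$, where
\[g=\mu^2D^{-3/2}t^{1/2-\alpha}=(1+o(1))\eps^2 .\]
Here $\hat C$ is $t^\alpha$ times the covariance of $\bar\xi$. It satisfies $\hat C(s,s')\lesssim(|s-s'|+\theta)^{-1/2}$ on $[0,2]^2$, and it converges pointwise to $|s-s'|^{-1/2}$ as $\eps\to0$ and $\alpha\to1/2$. We write $\tau_j=s_{j+1}-s_j$ and $\hat C_{jl}=\hat C(s_j,s_l)$. Given the $\tau_j$, the admissible values of $s_1$ form a set of length at most $\sum_j\tau_j$. We will use that $\int_0^1\int_1^2(s'-s)^{-1}ds'\,ds=2\log2$.

\paragraph{The mobility.} The derivative $\partial$ replaces one of the three factors $u$ by $1$, and the other two are paired. If the first or the last factor is replaced, then a gradient acts on a constant and the term vanishes. Replacing the middle one and writing $\tau=s_3-s_1$, we find
\[\frac{m(2t)-2m(t)}{\mu t}=-g\int_0^1\!\!\int_1^2\hat C_{13}\,\tau\int k^2e^{-(\tau+\theta)k^2}\frac{dk}{2\pi}\,ds_3\,ds_1+O(\eps^5).\]
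The integral in $k$ equals $(4\sqrt\pi)^{-1}(\tau+\theta)^{-3/2}$. By dominated convergence,
\begin{equation}\label{e:m}
\frac{m(2t)-2m(t)}{2\mu t}=-(1+o(1))\frac{\log2}{4\sqrt\pi}\,g .
\end{equation}

\paragraph{The variance at second order.} A pair of factors at time distance $\tau$ multiplies $e^{\mathrm iqx}$ by
\begin{equation}\label{e:Sigma}
-g\hat C\,q\int(q+k)e^{-\tau(q+k)^2-\theta k^2}\frac{dk}{2\pi}=-\frac{g\hat C\,\theta\,q^2}{\sqrt{4\pi}\,(\tau+\theta)^{3/2}}\;e^{-q^2\tau\theta/(\tau+\theta)}.
\end{equation}
Its contribution to $(V(2t)-2V(t))/r^2$ is $O(g\theta\log(1/\theta))=o(\eps^4)$. The factor $\theta$ reflects the independence of the columns, and it is the reason why $D$ only moves at fourth order.

\paragraph{The variance at fourth order.} There are three pairings. The pairing $(12)(34)$ is $O(q^4)$ and does not contribute.

In the pairing $(14)(23)$, the inner pair gives the factor \eqref{e:Sigma} at the momentum of the outer loop. Call this factor $\Sigma(k)$. The coefficient of $q^2$ is
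\[-2g\theta\,\hat C_{14}\int k^2e^{-(\tau_1+\tau_3+\theta)k^2}\Sigma(k)\frac{dk}{2\pi}=O\Big(\frac{g^2\theta^2\,\hat C_{14}\hat C_{23}}{(\tau_2+\theta)^{3/2}(\tau_1+\tau_3+\theta)^{5/2}}\Big).\]
Since $(\tau_1+\tau_2+\tau_3)\hat C_{14}\lesssim1$ and $\hat C_{23}\lesssim\theta^{-1/2}$, its time integral is $O(g^2\theta^{1/2})=o(\eps^4)$.

After shifting both momenta by $q$, the pairing $(13)(24)$ gives
\[g^2\hat C_{13}\hat C_{24}\;q\iint k_1k_2(k_1+k_2-q)\,e^{-\tau_1k_1^2-\tau_2(k_1+k_2-q)^2-\tau_3k_2^2-\theta(k_1-q)^2-\theta(k_2-q)^2}\frac{dk_1dk_2}{4\pi^2}.\]
Let $\sigma_1=\tau_1+\theta$, $\sigma_2=\tau_2$, $\sigma_3=\tau_3+\theta$ and $\Theta=\sigma_1\sigma_2+\sigma_2\sigma_3+\sigma_1\sigma_3$. The coefficient of $q^2$ is $g^2\hat C_{13}\hat C_{24}\,\mathcal B$, where
\begin{align*}
\mathcal B&=\iint k_1k_2\big(2(\sigma_2+\theta)(k_1+k_2)^2-1\big)e^{-\sigma_1k_1^2-\sigma_2(k_1+k_2)^2-\sigma_3k_2^2}\frac{dk_1dk_2}{4\pi^2}\\
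&=\frac{3\sigma_1\sigma_2\sigma_3+\theta\,(2\sigma_1\sigma_3-\sigma_2(\sigma_1+\sigma_3))}{8\pi\,\Theta^{5/2}}.
\end{align*}
Let $\sigma\geqslant\sigma'$ be the two largest $\sigma_j$. Then $\sigma'\geqslant\theta$, $\Theta\asymp\sigma\sigma'$ and $\hat C_{13}\hat C_{24}\lesssim(\sigma\sigma')^{-1/2}$. Hence $\hat C_{13}\hat C_{24}|\mathcal B|\lesssim\sigma^{-2}\sigma'^{-1}$. This bound is largest at $\theta=0$, where it is integrable on $[0,2]^3$ against the weight $\tau_1+\tau_2+\tau_3$. So dominated convergence applies. At $\theta=0$, homogeneity gives a constant $\mathcal J$ such that
\[\iint_{\tau_1+\tau_2+\tau_3=\tau}\frac{3\tau_1\tau_2\tau_3}{8\pi\,\Theta^{5/2}}\,\frac{d\tau_1\,d\tau_2}{\sqrt{(\tau_1+\tau_2)(\tau_2+\tau_3)}}=\frac{\mathcal J}\tau .\]
Since $x^2=-\partial_q^2e^{\mathrm iqx}|_{q=0}$, we conclude that
\begin{equation}\label{e:V}
\frac{V(2t)-2V(t)}{4Dt}=-(1+o(1))\,\mathcal J\,g^2\log2 .
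\end{equation}

\paragraph{The constant.} Let $H_\tau(w)=(4\pi\tau)^{-1/2}e^{-w^2/4\tau}$. We use the three identities
\[\frac{3\tau_1\tau_2\tau_3}{8\pi\Theta^{5/2}}=-\int_\RR w\,H'_{\tau_1}H'_{\tau_2}H'_{\tau_3}\,dw,\qquad\int_0^\infty e^{-z\tau}H'_\tau(w)\,d\tau=-\frac{\operatorname{sgn}w}2\,e^{-\sqrt z|w|},\]
and $\tau^{-1/2}=\frac2{\sqrt\pi}\int_0^\infty e^{-\tau y^2}dy$. Integrating the definition of $\mathcal J$ against $\tau e^{-\tau}d\tau$, we get
\[\mathcal J=-\frac1\pi\int_{\RR_+^2}\partial_z\Psi(y,z)\big|_{z=1}\,dy,\qquad\Psi(y,z)=\Big(\sqrt{z+y_1^2}+\sqrt{z+y_2^2}+\sqrt{z+y_1^2+y_2^2}\Big)^{-2}.\]
By homogeneity, $-z\,\partial_z\Psi=\frac12\operatorname{div}_y(y\Psi)$. The divergence theorem and the substitution $v=\tan(\phi/2)$ give
\[\mathcal J=\frac1{2\pi}\int_0^{\pi/2}\frac{d\phi}{(1+\cos\phi+\sin\phi)^2}=\frac1{4\pi}\int_0^1\frac{1+v^2}{(1+v)^2}\,dv=\frac{1-\log2}{2\pi}.\]
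Lemma \ref{l:flow} now follows from \eqref{e:match}, Lemma \ref{l:comp}, \eqref{e:m} and \eqref{e:V}. \qed

\end{document}
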